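\documentclass[11pt,a4paper]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{\textup{(\theenumi)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{qn}[thm]{Question}

\newcommand{\FA}{{\rm A}}
\newcommand{\FS}{{\rm B}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\Nat}{{\mathbb N}}
\newcommand{\Zahl}{{\mathbb Z}}
\newcommand{\norm}[1]{{\lVert#1\rVert}}
\newcommand{\dt}[1]{\textbf{#1}}

\title{On homomorphisms of Fourier algebras:\\ Cohen's theorem for solvable linear groups}
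\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For locally compact abelian groups $G$ and $H$, Cohen determined all homomorphisms from the Fourier algebra $\FA(G)$ to the Fourier--Stieltjes algebra $\FS(H)$. Later extensions assume that $G$ is virtually abelian [Host, 1986], or that the homomorphism is completely bounded [Ilie--Spronk, 2005] or contractive [Pham, 2010]. We determine all homomorphisms when $G$ is virtually solvable and linear and $H$ is arbitrary: each is induced by a map made of finitely many affine and anti-affine pieces. This proves a conjecture of Spronk for all simply connected solvable Lie groups and all finitely generated amenable linear groups. For solvable $G\leq\GL_d$ and discrete $H$, the number of pieces is bounded in terms of $d$ and the norm alone. As an application, we classify the Fourier algebras of virtually polycyclic groups up to algebra isomorphism.

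\bigskip\noindent
MSC2020: 43A30, 43A22 (primary); 03C45, 20F16, 46L07 (secondary)
\end{abstract}

\section{Introduction}

\subsection{Background context}
Let $G$ be a locally compact group, and let $\FA(G)$ and $\FS(G)$ be its Fourier and Fourier--Stieltjes algebras \cite{Eymard}. When $G$ is abelian, these are the group algebra and the measure algebra of the dual group. In that setting Cohen \cite{Cohen} showed that every homomorphism $\FA(G)\to\FS(H)$ is assembled from finitely many group homomorphisms and translations.

For non-abelian groups there is at least one further ingredient. The map $u\mapsto\check u$, where $\check u(x)=u(x^{-1})$, is an isometric automorphism of $\FA(G)$, and it is completely bounded only if $G$ is virtually abelian \cite{FR}. This automorphism underlies the amenability theory of Fourier algebras. Forrest and Runde \cite{FR} used the graph of inversion, the \emph{anti-diagonal}, to characterize the groups for which $\FA(G)$ is amenable. The Fourier--Stieltjes norm of the anti-diagonal bounds the amenability constant from below \cite{Runde,Choi}. Choi and Ghandehari \cite{CG} proved equality for certain quotients of Heisenberg groups, and conjectured it in general.

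These results measure how far one particular homomorphism is from those on Cohen's list. The present paper addresses the structural question behind them: is inversion the \emph{only} thing that has to be added to the list?

\subsection{The homomorphism problem}
Let $G$ and $H$ be locally compact groups. Write $G_\infty=G\cup\{\infty\}$ for the one-point compactification, with $\infty$ isolated if $G$ is compact, and extend functions on $G$ by $u(\infty)=0$. By Gelfand theory, every algebra homomorphism $\FA(G)\to\FS(H)$ is bounded and has the form $\Phi_\alpha(u)=u\circ\alpha$ for a unique continuous map $\alpha:H\to G_\infty$.

A map $\theta$ from a coset $C\subseteq H$ to $G$ is \dt{affine} if $\theta(xy^{-1}z)=\theta(x)\theta(y)^{-1}\theta(z)$ for all $x,y,z\in C$. It is \dt{anti-affine} if $x\mapsto\theta(x)^{-1}$ is affine. The \dt{open coset ring} of $H$ is the Boolean algebra generated by the open cosets. We call $\alpha$ \dt{mixed piecewise affine} if $\alpha^{-1}(G)$ is a finite disjoint union of sets $Y_i$ in the open coset ring, and each $\alpha|_{Y_i}$ extends to a continuous affine or anti-affine map on an open coset. If all these extensions can be taken affine, $\alpha$ is \dt{piecewise affine}.

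Every mixed piecewise affine map induces a homomorphism $\FA(G)\to\FS(H)$; see \cite[Proposition 2.10]{AEK}. We say that $G$ has the \dt{Cohen property} if the converse holds for every locally compact group $H$.

\begin{conj}[{Spronk \cite[Conjecture 4.8]{Spronk}}]\label{conj:spronk}
Amenable locally compact groups have the Cohen property.
\end{conj}

The closest earlier results are the following.
\begin{itemize}
\item Host \cite{Host} extended Cohen's theorem to virtually abelian $G$ and arbitrary $H$.
\item For amenable $G$, Ilie and Spronk \cite{IS} showed that $\Phi_\alpha$ is completely bounded exactly when $\alpha$ is piecewise affine. A gap in the topological part of the proof was filled by Daws~\cite{Daws}.
\item Pham \cite{Pham} described the contractive homomorphisms, extending Walter's work on isometric isomorphisms \cite{Walter}. Kuznetsova and Roydor \cite{KR} treated isomorphisms whose distortion is close to $1$.
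\end{itemize}
We know of no group in the literature, other than the virtually abelian ones, for which the Cohen property has been established. The difficulty is that the usual proof places the graph of $\alpha$ in the coset ring of $H\times G$. This requires tensoring $\Phi_\alpha$ with an identity map, and the conclusion is already false for inversion.

\subsection{New results}
A group is \dt{linear} if it is isomorphic, as an abstract group, to a subgroup of $\GL_d(k)$ for some $d$ and some field~$k$. Our main result is the following.

\begin{thm}[Cohen's theorem for solvable linear groups]\label{t:main}
Let $G$ be a locally compact group that is virtually solvable and linear, and let $H$ be any locally compact group. Then every algebra homomorphism $\FA(G)\to\FS(H)$ is induced by a mixed piecewise affine map.
\end{thm}

This applies to all simply connected solvable Lie groups, such as the real Heisenberg group and the $ax+b$ group. It also applies to closed solvable subgroups of $\GL_d$ over any local field, and to virtually polycyclic groups. Linearity is used only through a chain condition.

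\begin{dfn}\label{d:chain}
A group $G$ satisfies the \dt{word chain condition} if, for each group word $w(a,b)$ in two finite tuples of variables, there is some $n$ with the following property. Whenever $a_1,\dots,a_n,b_1,\dots,b_n$ are tuples from $G$ with $w(a_i,b_j)=e$ for all $i<j$, we have $w(a_i,b_i)=e$ for some~$i$. We write $\cN$ for the class of virtually solvable groups that satisfy this condition.
\end{dfn}

\begin{thm}\label{t:general}
Every locally compact group whose underlying group belongs to $\cN$ has the Cohen property.
\end{thm}

By Lemma \ref{l:class} below, Theorem \ref{t:general} contains both Theorem \ref{t:main} and the virtually abelian case. It also covers all finitely generated metabelian groups, since these embed in finite products of linear groups \cite{Wehr-meta}. Separating the affine pieces from the anti-affine ones, and applying \cite{IS}, we see that inversion accounts for every failure of complete boundedness.

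\begin{cor}
Let $G$ be as in Theorem \ref{t:general}. Every homomorphism $\FA(G)\to\FS(H)$ has the form $u\mapsto\Phi_1(u)+\Phi_2(\check u)$, where $\Phi_1,\Phi_2$ are completely bounded homomorphisms and $\Phi_1(u)\Phi_2(v)=0$ for all $u,v$.
\end{cor}

There is also a uniform version, which has content even for finite groups. The \dt{atoms} of a finite family of subsets of $H$ are the minimal non-empty sets in the Boolean algebra that it generates.

\begin{thm}[A uniform bound]\label{t:uniform}
For each $d\in\Nat$ and $K\geq1$ there is some $N$ with the following property. Let $G$ be a locally compact group that is isomorphic, as an abstract group, to a solvable subgroup of $\GL_d(k)$ for some field $k$. Let $H$ be discrete, and let $\Phi_\alpha:\FA(G)\to\FS(H)$ be a homomorphism of norm at most~$K$. Then there is a family of at most $N$ cosets in $H$, on each atom of which $\alpha$ is either identically $\infty$ or the restriction of an affine or anti-affine map.
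\end{thm}

We give two applications. The second is a version of Walter's theorem with no assumption on norms.

\begin{cor}\label{c:linear}
Let $G$ be a discrete linear group, which is either finitely generated or linear in characteristic zero. Then $G$ has the Cohen property if and only if it is amenable.
\end{cor}

\begin{cor}\label{c:iso}
Let $G$ be a discrete virtually polycyclic group and let $H$ be a locally compact group. The algebras $\FA(G)$ and $\FA(H)$ are isomorphic if and only if $H$ is discrete and there are partitions
\[ G=\bigsqcup_{i=1}^n g_iG_i,\qquad H=\bigsqcup_{i=1}^n h_iH_i \]
into cosets of finite-index subgroups, with $G_i\cong H_i$ for every $i$.
\end{cor}

Some hypothesis beyond solvability is needed in Theorem \ref{t:general}. Proposition \ref{p:example} gives a countable metabelian group without the Cohen property, so Conjecture \ref{conj:spronk} cannot hold for all amenable groups. We do not determine exactly which groups have the property. In particular, the case of ${\rm SU}(2)$ is left open.

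The paper is organized as follows. After the preliminaries in Section \ref{s:prelim}, we study the $G$-valued matrix $\alpha(xy)$ in Section \ref{s:matrices}. The chain condition allows a tensor power argument, which removes the norm of $\Phi_\alpha$ from the estimates for generic submatrices. A sixth-moment calculation then shows that the matrix factorizes generically, in one of two orders. In Section \ref{s:discrete} we use this to prove the discrete case and Theorem \ref{t:uniform}. Section \ref{s:topology} restores the topology, and Section \ref{s:applications} contains the applications and the example. Some open questions are listed in Section \ref{s:questions}, and two routine lemmas are proved in an appendix.

Several tools are borrowed from model theory. Definition \ref{d:chain} says that word equations are \emph{equations} in the sense of Pillay and Srour \cite{PS}. The use of stabilizers in Section \ref{s:discrete} is modelled on stable group theory, in particular on \cite{HP}. For the link between stability and weak almost periodicity, see \cite{BY,Conant}.

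\section{Preliminaries}\label{s:prelim}

\subsection{Notation and conventions}
Our reference for Fourier algebras is \cite{KL}. Groups are discrete unless a topology is mentioned, $G_d$ denotes $G$ with the discrete topology, and $\lambda$ denotes the left regular representation. For a discrete group $G$, the unit ball of $\FS(G)$ is closed under pointwise limits. Extension by zero embeds the Fourier--Stieltjes algebra of any subgroup isometrically in $\FS(G)$. In particular, $1_C\in\FS(G)$ for every coset $C$.

A coset $C$ is a left coset of the subgroup $C^{-1}C$ and a right coset of $CC^{-1}$. The coset \dt{generated} by a non-empty set consists of all \dt{alternating products} $d_0d_1^{-1}d_2\cdots d_{2n-1}^{-1}d_{2n}$ of its elements. We shall use Neumann's lemma \cite{Neumann}: in a finite cover of a group by cosets, those of finite index already form a cover.

\begin{dfn}
Let $\cC$ be a finite family of cosets in $H$. For an atom $Z$ of $\cC$, let $C_Z$ be the intersection of $H$ and all members of $\cC$ that contain $Z$. We say that $\cC$ is \dt{adapted} to $\alpha:H\to G\cup\{\infty\}$ if, on each atom $Z$, the map $\alpha$ is either identically $\infty$ or agrees with an affine or anti-affine map $\theta_Z:C_Z\to G$.
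\end{dfn}

\subsection{Ultrafilters and word equations}
For an ultrafilter $p$ on a set $Z$, principal or not, we write $\forall^p z\ P(z)$ to mean $\{z\colon P(z)\}\in p$. We also express this by saying that $P(z)$ holds for $p$-most~$z$. Ultrapowers and ultraproducts of sets and maps are denoted by a star.

Let $p_1,p_2,\dots$ be a finite or infinite list of ultrafilters on sets $Z_1,Z_2,\dots$. There is an ultrafilter on $\prod_i Z_i$ that contains a cylinder set $\{P(z_1,\dots,z_n)\}$ precisely when
\[ \forall^{p_1}z_1\cdots\forall^{p_n}z_n\ P(z_1,\dots,z_n), \]
since these cylinder sets have the finite intersection property. In the corresponding ultrapowers, the coordinate maps define elements $z_i\in Z_i^*$. We call $(z_i)$ a \dt{generic sequence} for $(p_i)$. Quantifiers over variables that do not occur in $P$ can of course be omitted.

The following lemma is proved in Appendix \ref{app:class}.

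\begin{lem}\label{l:class}
Linear groups and abelian groups satisfy the word chain condition. The class $\cN$ is closed under subgroups, finite direct products, finite extensions and ultrapowers.
\end{lem}

The point of the chain condition is that generic identities can be specialized.

\begin{lem}[Specialization]\label{l:box}
Let $G$ satisfy the word chain condition. For $1\leq i\leq n$, let $p_i$ be an ultrafilter on $Z_i$ and let $f_i:Z_i\to G^{k_i}$ be any map. Let $w$ be a word such that
\[ \forall^{p_1}z_1\cdots\forall^{p_n}z_n\quad w(f_1(z_1),\dots,f_n(z_n))=e. \]
Then there are $P_i\in p_i$ such that this equation holds everywhere on $P_1\times\dots\times P_n$.
\end{lem}

\begin{proof}
Let $\cF_i$ be the family of solution sets in $Z_i$ obtained by fixing all variables other than $z_i$. There is no sequence $E_1,E_2,\dots$ in $\cF_i$ whose partial intersections decrease strictly. Indeed, we could otherwise choose $t_j\in(\bigcap_{l<j}E_l)\setminus E_j$ for every $j$, contradicting Definition \ref{d:chain}. So the intersection $P_i$ of all members of $\cF_i\cap p_i$ is a finite intersection, and $P_i\in p_i$.

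Consequently, if the other variables are fixed and the equation holds for $p_i$-most $z_i$, then it holds for all $z_i\in P_i$. We may therefore remove the innermost quantifier and give $z_n$ any value in $P_n$. Repeating this for $z_{n-1},\dots,z_1$ proves the lemma.
\end{proof}

\subsection{Tame maps and tame matrices}
\begin{dfn}
Let $G$ and $H$ be discrete groups and let $K\geq1$. A map $\alpha:H\to G$ is \dt{$K$-tame} if $\norm{u\circ\alpha}_{\FS(H)}\leq K\norm{u}_{\FS(G)}$ for all $u\in\FS(G)$.

For sets $X$ and $Y$, a matrix $b:X\times Y\to G$ is \dt{$K$-tame} if, for each $u$ in the unit ball of $\FS(G)$, there are vectors $\xi_x,\eta_y$ of norm at most $\sqrt K$ in a Hilbert space with $u(b(x,y))=\langle\xi_x,\eta_y\rangle$. In other words, $u\circ b$ is a Schur multiplier of norm at most $K$.

We say \dt{tame} to mean $K$-tame for some $K$.
\end{dfn}

If $\alpha$ is tame, then so are the map $\check\alpha=\alpha(\cdot)^{-1}$ and the matrix $(x,y)\mapsto\alpha(xy)$. Tameness of matrices is preserved by transposition, and by deleting or repeating rows and columns. A matrix that depends on only one of its variables is tame.

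Suppose that $b$ is $K$-tame, that $c$ is an $m\times m$ scalar matrix, and that $\rho$ is a unitary representation of a subgroup containing the elements $b(x_i,y_j)$. Since coefficients of $\rho$ extend to $G$ with the same norm, we have
\begin{equation}\label{eq:schur}
\Bigl\lVert\sum_{i,j=1}^m c_{ij}\,\rho(b(x_i,y_j))\Bigr\rVert\leq Km\norm{c},
\end{equation}
where $\norm c$ is the operator norm.

\begin{lem}\label{l:transfer}\
\begin{enumerate}
\item Let $G,H$ be locally compact with $G_d$ amenable, and let $\Phi_\alpha:\FA(G)\to\FS(H)$ be a homomorphism. Then $\norm{u\circ\alpha}_{\FS(H_d)}\leq\norm{\Phi_\alpha}\norm{u}_{\FS(G_d)}$ for all $u\in\FS(G_d)$.
\item An ultraproduct of $K$-tame maps, or of $K$-tame matrices, is $K$-tame, provided that the ultraproduct of the target groups is amenable.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\rho$ be a unitary representation of an amenable discrete group $\Gamma$ that weakly contains the regular representation. Then $\rho$ is isometric on ${\rm C}^*(\Gamma)$. By the Hahn--Banach theorem, the unit ball of $\FS(\Gamma)$ is the pointwise-closed convex hull of the functions $\langle\rho(\cdot)\xi,\eta\rangle$ with $\xi,\eta$ unit vectors. The required norm bounds are preserved by convex combinations and pointwise limits, so it suffices to check them on these functions.

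For (a), take $\Gamma=G_d$ acting on $L^2(G)$. Normalized indicator functions of small neighbourhoods of $e$ give positive definite coefficients tending pointwise to $\delta_e$, so the weak containment holds. The coefficients in question lie in the unit ball of $\FA(G)$, and the bound follows.

For (b), take $\Gamma=G^*$, the ultraproduct of groups $G_\nu$, and let $\rho$ be the ultraproduct of their regular representations. It contains the regular representation of $G^*$. Each coefficient in question has the form $u((g_\nu))=\lim_\nu u_\nu(g_\nu)$ with $\norm{u_\nu}_{\FS(G_\nu)}\leq1$. Now take the ultraproduct of the representations and vectors that witness tameness for the functions~$u_\nu$.
\end{proof}

In particular, a tame map or matrix with values in $G\in\cN$ remains tame in every ultrapower, and its target $G^*$ again belongs to $\cN$.

\subsection{Stable relations}
We identify a relation $R\subseteq X\times Y$ with its indicator function. It is \dt{stable} if, for some $n$, there are no $x_1,\dots,x_n$ and $y_1,\dots,y_n$ such that $R(x_i,y_j)=1\iff i\leq j$. The following facts are standard; see Appendix \ref{app:stable}.

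\begin{lem}\label{l:stable}
Let $R$ be stable, and let $\cX$ be the closure of $\{R(\cdot,y)\colon y\in Y\}$ in $\{0,1\}^X$.
\begin{enumerate}
\item On $\cX$, the pointwise topology agrees with the weak topology of $\ell^\infty(X)$.
\item Each element of $\cX$ is a Boolean combination of finitely many functions $R(\cdot,y)$.
\item The space $\cX$ has finite Cantor--Bendixson rank.
\end{enumerate}
\end{lem}

By Ryll-Nardzewski's theorem, the weakly almost periodic functions on any group carry a unique two-sided invariant mean \cite[Section 3.1]{Greenleaf}. Let $C$ be a coset in $H$, let $x\in C$, and let $A\subseteq H$. If $s\mapsto1_A(sx)$ is weakly almost periodic on $CC^{-1}$, we denote its mean by $m_C(A)$. By invariance, this does not depend on $x$.

\section{Factorizing tame matrices}\label{s:matrices}

\subsection{A norm gap for two-by-two matrices}
The scalar matrix below is the one in Tsirelson's bound $2\sqrt2$ for the CHSH inequality. What matters is that $58/7>8$.

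\begin{lem}\label{l:gap}
Let $b_{11},b_{12},b_{21},b_{22}$ be elements of a group, and suppose that neither of the identities
\begin{equation}\label{eq:rectangle}
b_{22}=b_{21}b_{11}^{-1}b_{12},\qquad b_{22}=b_{12}b_{11}^{-1}b_{21}
\end{equation}
holds. Then there is a scalar $2\times2$ matrix $c$ with $\norm c=\sqrt2$ and $\norm{\sum c_{ij}\lambda(b_{ij})}^2\geq58/7$.
\end{lem}

\begin{proof}
Put $\varepsilon_{22}=-1$, and $\varepsilon_{ij}=1$ otherwise. Let $z_1,z_2,w_1,w_2$ be independent and uniformly distributed on the unit circle. Set $c_{ij}=\varepsilon_{ij}z_iw_j$, so that $\norm c=\sqrt2$, and put
\[ T=\sum_{i,j} c_{ij}\lambda(b_{ij}),\qquad \mu_k={\mathbb E}\,\langle(T^*T)^k\delta_e,\delta_e\rangle. \]
We expand $\mu_k$ as a sum over sequences $(t_1,\dots,t_{2k})$ of cells in $\{11,12,21,22\}$. For a cell $t$, let $n_t$ be its number of occurrences in even positions minus its number in odd positions. A sequence contributes precisely when
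\[ b_{t_1}^{-1}b_{t_2}\cdots b_{t_{2k-1}}^{-1}b_{t_{2k}}=e \]
and the matrix $(n_t)$ has zero row and column sums. The second condition says that $n_{11}=n_{22}=-n_{12}=-n_{21}=\ell$ for some integer $\ell$, and the contribution is then $(-1)^\ell$. Since $4|\ell|\leq2k$, we have $|\ell|\leq1$ when $k\leq3$.

If $k=2$ and $|\ell|=1$, then up to cyclic permutation and inversion the relation is one of those in \eqref{eq:rectangle}. So these sequences do not contribute.

Suppose that $k=3$ and $|\ell|=1$. For some cell $t$, the positions of one parity are filled by $11,22,t$ and those of the other parity by $12,21,t$. Thus $t$ occurs twice in one parity class and once in the other. The single occurrence is cyclically adjacent to two of the three positions of opposite parity, and hence to another occurrence of $t$. Cancelling this pair returns us to the case $k=2$, $|\ell|=1$. So these sequences do not contribute either.

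It follows that all contributions to $\mu_2$ and $\mu_3$ are positive. For $k=2$ there are $2\cdot4^2-4=28$ sequences with $\ell=0$, and all give freely trivial words. Hence $\mu_2=28$. For $k=3$, the freely trivial words correspond to closed walks of length $6$ from a vertex of the $4$-regular tree. Hence
\[ \mu_3\geq 2\cdot4\cdot3^2+2\cdot4^2\cdot3+4^3=232. \]
Since $\mu_3\leq\mu_2\max\norm T^2$, some choice of phases gives $\norm T^2\geq232/28=58/7$.
\end{proof}

\subsection{The tensor power argument}
Call a matrix $F:X\times Y\to G$ \dt{split} if it has the form $F(x,y)=f(x)g(y)$, or the form $F(x,y)=g(y)f(x)$, for some $f:X\to G$ and $g:Y\to G$.

\begin{prop}[Generic factorization]\label{p:split}
Let $G\in\cN$, let $b:X\times Y\to G$ be tame, and let $p$ and $r$ be ultrafilters on $X$ and $Y$. Then there is a split matrix $F$ such that
\[ \forall^px\,\forall^ry\ \ b(x,y)=F(x,y)\qquad\text{and}\qquad\forall^ry\,\forall^px\ \ b(x,y)=F(x,y). \]
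\end{prop}

\begin{proof}
Let $b$ be $K$-tame.

\emph{Step 1: endomorphisms.} Let $m\geq2$, and take a generic sequence $x_1,\dots,x_m$, $y_1,\dots,y_m$ for $(p,\dots,p,r,\dots,r)$. Put $B_{ij}=b^*(x_i,y_j)$, and let $\Lambda\leq G^*$ be generated by these elements. We claim that for any self-maps $\sigma,\tau$ of $\{1,\dots,m\}$, the assignment $B_{ij}\mapsto B_{\sigma(i)\tau(j)}$ extends to an endomorphism of $\Lambda$.

It suffices to show that $\sigma$ and $\tau$ separately preserve each relation $w((B_{ij}))=e$. Such a relation means that
\begin{equation}\label{eq:relation}
\forall^px_1\cdots\forall^px_m\,\forall^ry_1\cdots\forall^ry_m\quad w\bigl((b(x_i,y_j))_{i,j}\bigr)=e.
\end{equation}
Fix $x_1,\dots,x_m\in X$ for which the remaining statement holds, and apply Lemma \ref{l:box} to the map $y\mapsto(b(x_i,y))_i$. The equation then holds for all $y_1,\dots,y_m$ in some member of $r$. Thus $\tau$ preserves the relation.

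For $\sigma$, take a separate generic sequence $y_1',\dots,y_m'$ for $(r,\dots,r)$, with associated ultrapowers $G'$ and $b'$. Define $f:X\to(G')^m$ by $f(x)=(b'(x,y_j'))_j$. Then \eqref{eq:relation} says that $\forall^px_1\cdots\forall^px_m\ w(f(x_1),\dots,f(x_m))=e$ in $G'$. Since $G'\in\cN$, Lemma \ref{l:box} shows that this holds for all $x_1,\dots,x_m$ in some member of $p$. Thus $\sigma$ preserves the relation, and the claim is proved.

\emph{Step 2: one order of quantifiers.} We show that $(B_{ij})_{i,j\leq2}$ satisfies one of the identities \eqref{eq:rectangle}. The truth of each identity is independent of $m$. Suppose that both fail, take $m=2^n$, and let $c$ and $T=\sum_{i,j\leq2}c_{ij}\lambda(B_{ij})$ be given by Lemma \ref{l:gap}, applied in $\Lambda$.

Choose a bijection $(\sigma_1,\dots,\sigma_n):\{1,\dots,m\}\to\{1,2\}^n$, and use it to index the entries of $c^{\otimes n}$. Let $\psi_k$ be the endomorphism $B_{ij}\mapsto B_{\sigma_k(i)\sigma_k(j)}$, and let $\rho=\bigotimes_{k=1}^n(\lambda\circ\psi_k)$. Then
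\[ \sum_{i,j=1}^m(c^{\otimes n})_{ij}\,\rho(B_{ij})=T^{\otimes n}. \]
By Lemma \ref{l:transfer}, $b^*$ is $K$-tame. So \eqref{eq:schur} gives
\[ (58/7)^{n/2}\leq\norm T^n\leq K\,2^n\,2^{n/2}=K\,8^{n/2}, \]
which is false for large $n$.

Suppose that the first identity holds, that is,
\[ \forall^px_1\,\forall^px\,\forall^ry_1\,\forall^ry\quad b(x,y)=b(x,y_1)b(x_1,y_1)^{-1}b(x_1,y). \]
Fix a suitable $x_1\in X$ and put $g(y)=b(x_1,y)$. For $p$-most $x$ we can choose a suitable $y_1$, depending on $x$, and put $f(x)=b(x,y_1)b(x_1,y_1)^{-1}$. For other $x$, put $f(x)=e$. The second identity is treated in the same way, with the factors reversed. In either case we obtain a split $F$ with $\forall^px\,\forall^ry\ b=F$.

\emph{Step 3: the other order.} Applying Step 2 to the transpose gives a split $F'$ with $\forall^ry\,\forall^px\ b=F'$. It suffices to show that $F=F'$ on some $P\times Q$ with $P\in p$ and $Q\in r$.

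Take an infinite generic sequence $x_1,y_1,x_2,y_2,\dots$ for $(p,r,p,r,\dots)$. Then $b^*(x_i,y_j)$ equals $F^*(x_i,y_j)$ for $i\leq j$, and equals $F'^*(x_i,y_j)$ for $i>j$. Let $D\subseteq G^*$ be the coset generated by all the elements $F^*(x_k,y_l)$. Since $b^*$ is tame, $1_D(b^*(x_i,y_j))=\langle\xi_i,\eta_j\rangle$ for bounded sequences in a Hilbert space. The two iterated limits of this matrix along a free ultrafilter on $\Nat$ therefore agree. As the matrix equals $1$ for $i\leq j$, it equals $1$ for some $i>j$.

For this pair, $F'^*(x_i,y_j)$ is an alternating product of elements $F^*(x_k,y_l)$. Since $F$ and $F'$ are split, Lemma \ref{l:box} applies to this equation. So there are $P\in p$ and $Q\in r$ such that it holds whenever all the $x$-variables lie in $P$ and all the $y$-variables lie in $Q$. Give all $x$-variables the same value $x\in P$, and all $y$-variables the same value $y\in Q$. The alternating product collapses, leaving $F'(x,y)=F(x,y)$.
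\end{proof}

\begin{cor}\label{c:stable}
Let $G\in\cN$, let $b_1,\dots,b_k:X\times Y\to G$ be tame, and let $w$ be a word. Then the relation $R=\{(x,y)\colon w(b_1(x,y),\dots,b_k(x,y))=e\}$ is stable.
\end{cor}

\begin{proof}
Suppose not. After passing to an ultrapower, which preserves the hypotheses, there are infinite sequences with $R(x_i,y_j)=1\iff i\leq j$. Push forward a free ultrafilter on $\Nat$ along these sequences, to obtain $p$ and $r$. Then $\forall^px\,\forall^ry\ R=1$, while $\forall^ry\,\forall^px\ R=0$.

By Proposition \ref{p:split}, both statements remain true when each $b_l$ is replaced by a suitable split matrix. But then Lemma \ref{l:box} and the first statement show that the equation holds on some $P\times Q$ with $P\in p$ and $Q\in r$. This contradicts the second statement.
\end{proof}

\section{The homomorphism theorem for discrete groups}\label{s:discrete}

Until Section \ref{ss:finish}, we fix $G\in\cN$, a discrete group $H$ and a tame map $\alpha:H\to G$. \dt{Definable} means first-order definable, with parameters, in the structure formed by the two groups and $\alpha$. We keep track of definability only for the sake of Theorem \ref{t:uniform}.

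For an ultrafilter $p$ on $H$ and $n\geq0$, define an ultrafilter $p_n$ by
\[ A\in p_n\iff\forall^px_0\cdots\forall^px_{2n}\quad x_0x_1^{-1}x_2\cdots x_{2n-1}^{-1}x_{2n}\in A. \]
Every coset that belongs to $p$ also belongs to $p_n$. We first show that $\alpha$ agrees with an affine or anti-affine map $p_n$-almost everywhere for large $n$, and then descend to $n=0$.

\subsection{Stabilizers}
A \dt{stable system} consists of a definable set $X$, a definable right action of $H$ on $X$, and a definable stable relation $R\subseteq X\times H$ such that $R(t\cdot x,z)=R(t,xz)$. We write $A_t=\{z\in H\colon R(t,z)=1\}$.

\begin{lem}\label{l:stabilizer}
Given a stable system and an ultrafilter $p$ on $H$, there are a definable coset $C\in p$, a definable function $F:X\to\{0,1\}$ and $n_0\in\Nat$, such that for all $t\in X$:
\begin{enumerate}
\item if $n\geq n_0$, then $A_t\in p_n\iff F(t)=1$;
\item $F(t\cdot s)=F(t)$ for all $s\in CC^{-1}$;
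\item $m_{C'}(A_t)=F(t)$ for every coset $C'\in p$ contained in $C$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cX$ be as in Lemma \ref{l:stable}. The formula $(x\cdot E)(t)=E(t\cdot x)$ defines an action of $H$ on $\cX$ by homeomorphisms, which therefore preserves Cantor--Bendixson rank. So a limit of translates of $E$ along an ultrafilter has rank at least that of $E$. If the ranks are equal, then most of those translates are equal to the limit, since otherwise the limit is an accumulation point of points of its own rank.

Put $F_n=\lim_{z\to p_n}R(\cdot,z)$ and $F_n'=\lim_{y\to p}y^{-1}\cdot F_n$. Then $F_{n+1}=\lim_{x\to p}x\cdot F_n'$. The ranks of $F_0,F_0',F_1,F_1',\dots$ are non-decreasing and bounded, so they are constant from some $F_{n_0}$ onwards. For $n\geq n_0$ and $p$-most $x$ we thus have both $x^{-1}\cdot F_n=F_n'$ and $x\cdot F_n'=F_{n+1}$. Hence $F_{n+1}=F_n$.

Set $F=F_{n_0}$ and $C=\{x\colon x\cdot F_{n_0}'=F\}$. Then $C\in p$, and $C$ is a right coset of the stabilizer of $F$. This gives (a) and (b). By Lemma \ref{l:stable}(b), $F$ and $F'_{n_0}$ are definable, and hence so is $C$.

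For (c), let $S=C'C'^{-1}$. For $z\in C'$, the function $s\mapsto1_{A_t}(sz)=R(t\cdot s,z)$ is weakly almost periodic on $S$, by Lemma \ref{l:stable}(a), and its mean is $m_{C'}(A_t)$. As $z\to p_{n_0}$, these functions converge weakly to $s\mapsto F(t\cdot s)$, which is the constant $F(t)$. Since the mean is weakly continuous, (c) follows.
\end{proof}

\subsection{Constructing the affine maps}
Write $p\sim q$ if the ultrafilters $p$ and $q$ on $H$ contain the same definable cosets.

\begin{prop}\label{p:germ}
For each ultrafilter $p$ on $H$, there are a definable coset $C_0\in p$ and a definable affine or anti-affine map $\theta:C_0\to G$ with the following property. For every $q\sim p$, the set $\{z\in C_0\colon\alpha(z)=\theta(z)\}$ belongs to $q_n$ for all sufficiently large $n$.
\end{prop}

\begin{proof}
\emph{Step 1: a homomorphism.} Let $X=H\times H\times G$, with $(h,h',g)\cdot x=(hx,h'x,g)$, and put
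\[ A_{(h,h',g)}=\{z\colon\alpha(hz)=g\,\alpha(h'z)\}. \]
By Corollary \ref{c:stable} this is a stable system, and so is its analogue for $\check\alpha$. Apply Lemma \ref{l:stabilizer} to both. Let $C\in p$ be the intersection of the two resulting cosets, let $S=CC^{-1}$, and let $r=p_n$ with $n$ large enough for both systems. Fix $x_0\in C$.

Apply Proposition \ref{p:split} to the matrix $(x,z)\mapsto\alpha(xx_0^{-1}z)$. Replacing $\alpha$ by $\check\alpha$ reverses the order of the factors, and does not affect the statement being proved. So we may assume that there are maps $f,f':H\to G$ and a set $P\in p$ contained in $C$, such that
\begin{equation}\label{eq:factor}
\forall^rz\quad\alpha(xx_0^{-1}z)=f(x)f'(z)\qquad\text{for every }x\in P.
\end{equation}
Let $F$ be the function given by Lemma \ref{l:stabilizer} for $\alpha$, and put
\[ S_0=\{s\in S\colon F(s,e,g)=1\text{ for some }g\in G\}. \]
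For $s\in S_0$ the element $g$ is unique; call it $\varphi(s)$. Thus $S_0$ and $\varphi$ are definable, $e\in S_0$, and
\begin{equation}\label{eq:equivariant}
\forall^rz\quad\alpha(sz)=\varphi(s)\alpha(z)\qquad\text{for every }s\in S_0.
\end{equation}
If $s,s'\in S_0$, then \eqref{eq:equivariant} gives $F(s,s',\varphi(s)\varphi(s')^{-1})=1$. Since $F$ is $S$-invariant, it follows that $F(ss'^{-1},e,\varphi(s)\varphi(s')^{-1})=1$. So $S_0$ is a subgroup and $\varphi$ is a homomorphism.

Similarly, if $x,x'\in P$, then \eqref{eq:factor} gives $F(xx_0^{-1},x'x_0^{-1},f(x)f(x')^{-1})=1$. Acting by $x_0x'^{-1}\in S$, we find that $xx'^{-1}\in S_0$. So for a fixed $x_1\in P$, the definable coset $C_0=S_0x_1$ contains $P$ and belongs to~$p$.

\emph{Step 2: the translation.} Define $\beta:H\to G$ by $\beta(z)=\varphi(zx_1^{-1})$ on $C_0$ and $\beta(z)=e$ elsewhere. This map is definable. It is tame, because $u\circ\beta$ is the sum of $u(e)(1-1_{C_0})$ and a translate of the extension by zero of $u\circ\varphi$. By Corollary \ref{c:stable}, the sets
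\[ E_{(h,g)}=\{z\colon\alpha(hz)=\beta(hz)\,g\}\qquad((h,g)\in H\times G) \]
form a stable system. Let $C_1\in p$ be the intersection of $C_0$ with the coset that Lemma \ref{l:stabilizer} provides for this system and $p$. Put $S_1=C_1C_1^{-1}\subseteq S_0$.

For $z\in C_1$, let $\kappa_z$ be the indicator function of $\{s\in S_1\colon\alpha(sz)=\varphi(s)\alpha(z)\}$. By \eqref{eq:equivariant}, $\kappa_z\to1$ pointwise as $z\to r$. The relation $(s,z)\mapsto\kappa_z(s)$ is stable by Corollary \ref{c:stable}, so the convergence is weak.

Put $g_z=\beta(z)^{-1}\alpha(z)$. Since $\beta(sz)=\varphi(s)\beta(z)$, we have $\kappa_z(s)=1_{E_{(e,g_z)}}(sz)$. Taking means gives $m_{C_1}(E_{(e,g_z)})\to1$. In particular, there is some $g\in G$ such that $E=E_{(e,g)}$ has $m_{C_1}(E)>0$. By Lemma \ref{l:stabilizer}(c), $m_{C'}(E)=1$ for every coset $C'\in p$ contained in $C_1$.

Define $\theta(z)=\beta(z)g$ on $C_0$. This is a definable affine map, and it agrees with $\alpha$ exactly on $E\cap C_0$. Let $q\sim p$, and let $C_2\in q$ be given by Lemma \ref{l:stabilizer} for the same system and~$q$. The coset $C_1\cap C_2$ belongs to both $p$ and $q$, so $m_{C_1\cap C_2}(E)=1$. Parts (c) and (a) of that lemma, applied to $q$, show that $E\in q_n$ for all large $n$. Since $C_0\in q_n$ as well, the proof is complete.
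\end{proof}

\subsection{Removing the exceptional set}
So far we have used only the tameness of the matrix $\alpha(xy)$. The next step uses the full hypothesis on $\alpha$.

\begin{prop}\label{p:descend}
Let $q$ be an ultrafilter on $H$, let $C\in q$ be a coset, and let $\theta:C\to G$ be affine or anti-affine. If $E=\{z\in C\colon\alpha(z)=\theta(z)\}$ belongs to $q_n$ for all large $n$, then $E\in q$.
\end{prop}

\begin{proof}
Passing to pointwise inverses if necessary, we may assume that $\theta$ is affine. Choose $N\geq1$ such that $E\in q_n$ for $n\geq N$. Let $z_1,z_2,\dots\in C^*$ be a generic sequence for $(q,q,\dots)$, and let $D\subseteq G^*$ be the coset generated by the elements $\theta^*(z_i)$. Since $\alpha^*$ is tame, we can write
\[ 1_D(\alpha^*(h))=\langle\pi(h)\xi,\eta\rangle\qquad(h\in H^*) \]
for a unitary representation $\pi$ of $H^*$.

For $n\geq N$ and $i_0<\dots<i_{2n}$, the alternating product $z_{i_0}z_{i_1}^{-1}\cdots z_{i_{2n}}$ lies in $E^*$, so $\alpha^*$ maps it into $D$. Let $T$ be the weak operator limit of $\pi(z_i)$ along a free ultrafilter on $\Nat$. Taking limits successively in $i_{2n},\dots,i_0$ gives
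\[ \langle(TT^*)^nT\xi,\eta\rangle=1\qquad(n\geq N). \]
The polynomial $Q_k(t)=1-(1-t^N)^k$ involves only powers $t^n$ with $n\geq N$, and its coefficients sum to $1$. Hence $\langle Q_k(TT^*)T\xi,\eta\rangle=1$. As $k\to\infty$, the operators $Q_k(TT^*)$ converge strongly to the range projection of the contraction $T$. Therefore $\langle T\xi,\eta\rangle=1$.

It follows that $\alpha^*(z_i)\in D$ for some $i$. That is, $\alpha^*(z_i)$ equals an alternating product of elements $\theta^*(z_j)$. By Lemma \ref{l:box}, there is a set $P\in q$, contained in $C$, such that this equation holds whenever all its variables lie in $P$. Giving them all the same value $z\in P$ yields $\alpha(z)=\theta(z)$. Thus $P\subseteq E$.
\end{proof}

\subsection{Adapted families and the uniform bound}\label{ss:finish}

\begin{thm}\label{t:discrete}
Let $G\in\cN$ and let $H$ be any discrete group. Every tame map $\alpha:H\to G$ has an adapted family in which the cosets and the maps $\theta_Z$ are definable.
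\end{thm}

\begin{proof}
Let $\mathcal B$ be the Boolean algebra generated by the definable cosets. Given an ultrafilter $p$ on $H$, take $C_0$ and $\theta$ from Proposition \ref{p:germ}, and put $E=\{z\in C_0\colon\alpha(z)=\theta(z)\}$. By Proposition \ref{p:descend}, $E\in q$ for every $q\sim p$.

It follows that $E$ contains some $U_p\in p\cap\mathcal B$. Otherwise the sets $U\setminus E$, for $U\in p\cap\mathcal B$, would have the finite intersection property, and would lie in an ultrafilter $q\sim p$ with $E\notin q$.

By compactness of the space of ultrafilters, finitely many of the sets $U_p$ cover $H$. Let $\cC$ consist of the corresponding cosets $C_0$, together with finitely many definable cosets that generate these sets $U_p$. Each atom $Z$ of $\cC$ lies in one of the sets $U_p$, and we take $\theta_Z$ to be the restriction to $C_Z$ of the corresponding $\theta$.
\end{proof}

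We now allow the value $\infty$. Let $G,H$ be locally compact with $G_d\in\cN$, and let $\Phi_\alpha:\FA(G)\to\FS(H)$ have norm at most $K$. Put $Y=\alpha^{-1}(G)$, and define
\[ \alpha^+:H_d\to G_d\times\Zahl/2\Zahl,\qquad
\alpha^+(h)=\begin{cases}(\alpha(h),0)&\text{if }h\in Y,\\(e,1)&\text{otherwise.}\end{cases} \]
Then $u\circ\alpha^+=u(\cdot,0)\circ\alpha+u(e,1)(1-1_Y)$, where $1_Y=1_G\circ\alpha$. By Lemma \ref{l:transfer}(a), $\alpha^+$ is $(2K+1)$-tame.

Given a family of $N$ cosets adapted to $\alpha^+$, adjoin the non-empty sets $\theta_Z^{-1}(G\times\{0\})$, which are cosets. The result is a family of at most $N+2^N$ cosets adapted to $\alpha$. So Theorem \ref{t:discrete} gives the following.

\begin{cor}\label{c:adapted}
Let $G,H$ be locally compact with $G_d\in\cN$. For every homomorphism $\Phi_\alpha:\FA(G)\to\FS(H)$, some finite family of cosets in $H_d$ is adapted to $\alpha$.
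\end{cor}

\begin{proof}[The proof of Theorem \ref{t:uniform}]
By the preceding discussion, it suffices to bound the size of a smallest family adapted to $\alpha^+$. If there is no bound, we obtain $(2K+1)$-tame maps $\alpha_\nu^+:H_\nu\to G_\nu\times\Zahl/2\Zahl$, with $G_\nu\leq\GL_d(k_\nu)$ solvable, such that every family adapted to $\alpha^+_\nu$ has more than $\nu$ members.

Take an ultraproduct along a free ultrafilter on $\Nat$. The group $G^*$ is linear over the field $k^*$. It is solvable, because Zassenhaus's theorem bounds the derived length of $G_\nu$ in terms of $d$ alone \cite[Chapter 3]{Wehr-book}. So $G^*\times\Zahl/2\Zahl\in\cN$, and the ultraproduct of the maps is tame by Lemma \ref{l:transfer}(b).

Theorem \ref{t:discrete} provides an adapted family for this map, of size $N$ say, with definable cosets and maps. Once the defining formulas are fixed, the assertion that they give an adapted family for some choice of parameters is a first-order sentence. By \L o\'s's theorem, it holds for arbitrarily large $\nu$. This is a contradiction when $\nu\geq N$.
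\end{proof}

\section{Passing to locally compact groups}\label{s:topology}

The cosets in Corollary \ref{c:adapted} need not be open. As explained in \cite{Daws}, some care is required here, since a locally compact group may have proper dense subgroups of finite index. The argument in that paper starts from a graph in the coset ring, which we do not have. We use idempotent ultrafilters instead.

Call a subgroup $L$ of a locally compact group $H$ \dt{nearly open} if finitely many left cosets of $L$ cover a neighbourhood $V$ of $e$. This property passes to finite intersections and to subgroups of finite index. If $L$ is nearly open, then $\overline L$ has non-empty interior and so is open. Moreover $\overline L\subseteq VL$, so $L$ has finite index in $\overline L$.

\begin{lem}\label{l:nearly open}
Let $\alpha:H\to G_\infty$ be continuous, and let $\cC$ be a family adapted to $\alpha$ with as few members as possible. Then $C^{-1}C$ is nearly open for every $C\in\cC$.
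\end{lem}

\begin{proof}
Suppose that $L=C^{-1}C$ is not nearly open for some $C\in\cC$. The ultrafilters on $H$ form a compact right topological semigroup, in which $A\in pq\iff\forall^px\,\forall^qy\ xy\in A$. Those that converge to $e$ and contain no left coset of $L$ form a closed subsemigroup, which is non-empty by our assumption on $L$. By the Ellis--Numakura lemma \cite[Theorem 2.5]{HS}, it contains an idempotent $p$.

Any coset in $p$ contains elements $x$, $y$ and $xy$, and so is a subgroup. Hence, for any coset $D$ and any $x\in H$,
\begin{equation}\label{eq:idempotent}
\forall^py\ \ xy\in D\quad\iff\quad x\in D\text{ and }D^{-1}D\in p.
\end{equation}
The family $\cC'=\{D\in\cC\colon D^{-1}D\in p\}$ omits $C$. We obtain a contradiction by showing that it is adapted to $\alpha$.

Let $Z'$ be an atom of $\cC'$, and put $Z=Z'\setminus\bigcup(\cC\setminus\cC')$. By \eqref{eq:idempotent}, each $x\in Z'$ satisfies $xy\in Z$ for $p$-most $y$. In particular $Z$ is non-empty, so it is an atom of $\cC$, and $C_Z=C_{Z'}$. By continuity, $\alpha(x)=\lim_{y\to p}\alpha(xy)$. So if $\alpha=\infty$ on $Z$, the same is true on $Z'$.

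Otherwise $\alpha=\theta_Z$ on $Z$. We may assume that $\theta_Z$ is affine, since the other case follows by taking pointwise inverses. There is a homomorphism $\varphi$ on $C_Z^{-1}C_Z$ with $\theta_Z(xy)=\theta_Z(x)\varphi(y)$ for $x\in C_Z$. Hence
\[ \alpha(x)=\lim_{y\to p}\theta_Z(x)\varphi(y)\qquad(x\in Z'). \]
Taking $x\in Z$ shows that $\varphi(y)\to e$. Therefore $\alpha=\theta_Z$ on all of $Z'$.
\end{proof}

\begin{proof}[The proof of Theorems \ref{t:main} and \ref{t:general}]
By Lemma \ref{l:class}, it suffices to prove Theorem \ref{t:general}. Let $\Phi_\alpha:\FA(G)\to\FS(H)$ be a homomorphism, and use Corollary \ref{c:adapted} to choose an adapted family of minimal size. By Lemma \ref{l:nearly open}, $\alpha^{-1}(G)$ is a finite disjoint union of sets
\begin{equation}\label{eq:piece}
Z=C\setminus(C_1\cup\dots\cup C_k),
\end{equation}
where the $C_j\subseteq C$ are cosets, the subgroups $L=C^{-1}C$ and $L_j=C_j^{-1}C_j$ are nearly open, and $\alpha$ agrees on $Z$ with an affine or anti-affine map $\theta:C\to G$. By splitting $C$ into cosets of the intersection of those $L_j$ that have finite index in $L$, we may assume that every $L_j$ has infinite index in $L$.

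Since $L_j$ has finite index in $\overline{L_j}$, the subgroup $\overline{L_j}\cap L$ also has infinite index in $L$. By Neumann's lemma, there is some $x\in C$ outside $\bigcup_j\overline{C_j}$. On a neighbourhood of $x$ in $C$ we have $\theta=\alpha$, so $\theta$ is continuous at $x$, and hence everywhere. Locally compact groups are complete, so $\theta$ extends to a continuous affine or anti-affine map from the open coset $\overline C$ to $G$. By continuity, this extension agrees with $\alpha$ on $\overline Z$. In particular, $\overline Z\subseteq\alpha^{-1}(G)$.

Let $M=L\cap\bigcap_jL_j$, which is nearly open and satisfies $ZM=Z$. The set $Z\overline M$ is a union of cosets of an open subgroup, so it is clopen and equals $\overline Z$. It is also a finite union of right translates of $Z$. Hence $1_{\overline Z}$ is continuous and belongs to $\FS(H_d)$, so it belongs to $\FS(H)$ by \cite{Eymard}. By Host's idempotent theorem \cite{Host}, $\overline Z$ lies in the open coset ring.

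The finitely many sets $\overline Z$ cover $\alpha^{-1}(G)$. Making them disjoint shows that $\alpha$ is mixed piecewise affine.
\end{proof}

\section{Applications and an example}\label{s:applications}

We need a simple test to show that a map is not mixed piecewise affine.

\begin{lem}\label{l:test}
Let $H$ be discrete, let $\alpha:H\to G_\infty$ be mixed piecewise affine, and let $(x_n)$ be a sequence in $\alpha^{-1}(G)$. Then for some $i<j<k$, the value $\alpha(x_ix_j^{-1}x_k)$ is equal to $\alpha(x_i)\alpha(x_j)^{-1}\alpha(x_k)$ or to $\alpha(x_k)\alpha(x_j)^{-1}\alpha(x_i)$.
\end{lem}

\begin{proof}
Let $p$ be the image of a free ultrafilter under $n\mapsto x_n$. If a left coset $aL$ belongs to $p_1$, then some left coset of $L$ belongs to $p$. That coset also belongs to $p_1$, and so equals $aL$. Thus $p$ and $p_1$ contain the same members of the coset ring. The piece of $\alpha$ that belongs to $p$ therefore contains $x_i$, $x_j$, $x_k$ and $x_ix_j^{-1}x_k$ for some $i<j<k$.
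\end{proof}

\begin{proof}[The proof of Corollary \ref{c:linear}]
By the Tits alternative \cite{Tits}, $G$ is either virtually solvable or contains a non-abelian free group. In the first case $G$ is amenable, and Theorem \ref{t:main} applies.

In the second case $G$ is not amenable, and we use Leinert sets as in \cite{IS}. Let $E=\{x_1,x_2,\dots\}$ freely generate a subgroup of $G$. By \cite{Leinert}, we have $1_Eu\in\ell^2(G)\subseteq\FA(G)$ for every $u\in\FA(G)$. So $u\mapsto1_Eu$ is a homomorphism. It is induced by the map that is the identity on $E$ and $\infty$ elsewhere. Since $x_ix_j^{-1}x_k\notin E$ for $i<j<k$, this map fails the test in Lemma \ref{l:test}.
\end{proof}

\begin{proof}[The proof of Corollary \ref{c:iso}]
Given such partitions, we have algebra isomorphisms $\FA(G)\cong\bigoplus_i\FA(G_i)\cong\bigoplus_i\FA(H_i)\cong\FA(H)$.

Conversely, an isomorphism $\FA(G)\to\FA(H)$ is induced by a homeomorphism $\alpha:H\to G$, so $H$ is discrete. The group $G$ is linear by the Auslander--Swan theorem \cite[Chapter 2]{Wehr-book}. The proof of Theorem \ref{t:main} therefore partitions $H$ into sets $Z$ as in \eqref{eq:piece}, with each $C_j$ of infinite index in $C$ and with $\alpha=\theta$ on $Z$.

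Each $\theta$ is injective. Indeed, for any $y\in C^{-1}C$, Neumann's lemma gives some $x$ with $x,xy\in Z$, and then $\theta(x)=\theta(xy)$ forces $y=e$. So the sets $\alpha(Z)=\theta(C)\setminus\bigcup_j\theta(C_j)$ form a partition of $G$ of the same kind, and $C$ and $\theta(C)$ are cosets of isomorphic groups.

In any partition of this kind, the cosets $C$ of finite index themselves partition the group. They cover it by Neumann's lemma. If two of them met, their intersection would have finite index and would be covered by the removed cosets, which is impossible.

It follows that each of $G$ and $H$ has a finite-index subgroup that embeds in the other. So $H$ is virtually polycyclic, with the same Hirsch length as $G$. A subgroup of a virtually polycyclic group has finite index exactly when it has full Hirsch length. Hence $C$ has finite index in $H$ if and only if $\theta(C)$ has finite index in $G$, and these cosets give the required partitions.
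\end{proof}

Finally, we show that the chain condition cannot be omitted from Theorem \ref{t:general}. The construction imitates the Jordan--Wigner representation of anticommuting operators.

\begin{prop}\label{p:example}
The metabelian group $G=\bigoplus_{n\geq1}S_3$ does not have the Cohen property.
\end{prop}

\begin{proof}
Let $t\in S_3$ be a transposition and let $a$ be a $3$-cycle. Put $g_j=(t,\dots,t,a,e,e,\dots)$, with $a$ in position $j$. Let $\alpha:G\to G$ interchange $g_j$ and $g_j^{-1}$ for every $j$, and fix all other points.

For $i<j$, conjugation by $g_j^{\pm1}$ inverts $g_i$. So the skew-adjoint operators $T_j=\lambda(g_j)-\lambda(g_j^{-1})$ anticommute. For finitely supported real $(c_j)$ we get $(\sum c_jT_j)^2=\sum c_j^2T_j^2$, and hence $\norm{\sum c_jT_j}\leq2\norm c_2$. By duality, $\sum_j|u(g_j)-u(g_j^{-1})|^2<\infty$ for each $u\in\FA(G)$. Thus $u\circ\alpha-u\in\ell^2(G)\subseteq\FA(G)$, and $\Phi_\alpha$ is an automorphism of $\FA(G)$.

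For $i<j<k$, the $j$th coordinate of $g_ig_j^{-1}g_k$ is $a^{-1}t\notin\{e,t,a,a^{-1}\}$, so $\alpha$ fixes this element. Its $k$th coordinate is $a$, whereas both products in Lemma \ref{l:test} have $k$th coordinate $a^{-1}$. So $\alpha$ is not mixed piecewise affine.
\end{proof}

\section{Concluding remarks and questions}\label{s:questions}

We used solvability only to ensure that ultrapowers of $G_d$ are amenable. This fails for some amenable linear groups, even though they satisfy the chain condition.

\begin{qn}
Does the compact group ${\rm SU}(2)$ have the Cohen property? Does the discrete group ${\rm SL}_2(\overline{\mathbb F}_p)$?
\end{qn}

Both negative results in Section \ref{s:applications} come from sequences $g_n\neq g_n'$ in $G_\infty$ such that $\sum_n|u(g_n)-u(g_n')|^2<\infty$ for all $u\in\FA(G)$.

\begin{qn}
Does every locally compact group without such sequences have the Cohen property?
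\end{qn}

Our proof of Theorem \ref{t:uniform} gives no explicit bound. For inversion on a finite group, the norm of the graph is known exactly \cite{Choi}, and explicit estimates for general homomorphisms would be a natural complement to that formula and to those of \cite{CG}.

\begin{qn}
How does the best constant $N$ in Theorem \ref{t:uniform} grow with $d$ and $K$?
\end{qn}

\appendix
\section{Additional proofs}

\subsection{The word chain condition}\label{app:class}
\begin{proof}[The proof of Lemma \ref{l:class}]
Call $(a_i,b_i)_{i=1}^n$ a \emph{chain} for $w$ if $w(a_i,b_j)=e$ for $i<j$ and $w(a_i,b_i)\neq e$ for all $i$. We must bound the length of chains.

Suppose that $G\leq\GL_d(k)$. Choose a matrix entry $P_i(b)$ of $w(a_i,b)-I$ that is non-zero at $b=b_i$. Since $P_i(b_j)=0$ for $i<j$, the functions $P_i$ are linearly independent. They are polynomials in the entries of the matrices in $b$ and of their inverses, of degree at most the length of $w$. This bounds $n$.

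If $G$ is abelian, then $w(a_2,b_2)=w(a_2,b_3)w(a_1,b_3)^{-1}w(a_1,b_2)$. So there is no chain of length $3$.

The absence of chains of a given length passes to subgroups and ultrapowers. In a finite product, a long chain has a long subchain on which the elements $w(a_i,b_i)$ are all non-trivial in the same coordinate. This deals with products.

Now let $G_0$ have finite index in $G$ and satisfy the condition. We may assume that $G_0$ is normal, so that $G$ embeds in $G_0^Q\rtimes Q$ with $Q=G/G_0$. A long chain has a long subchain on which the $Q$-components of $a_i$ and $b_i$ do not depend on $i$. On this subchain the $Q$-component of $w(a_i,b_j)$ is constant, and hence trivial. Each $G_0$-coordinate of $w(a_i,b_j)$ is a fixed word, from a finite list, in the $G_0$-coordinates of $a_i$ and $b_j$. We conclude as for products.

Finally, virtual solvability is preserved by all four operations.
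\end{proof}

\subsection{Properties of stable relations}\label{app:stable}
\begin{proof}[The proof of Lemma \ref{l:stable}]
If the two iterated limits of $R(x_i,y_j)$ existed and were different, we could extract arbitrarily long configurations of the forbidden kind. So by Grothendieck's double limit criterion \cite{Groth}, the functions $R(\cdot,y)$ form a relatively weakly compact subset of $\ell^\infty(X)$. This gives (a).

By (a) and Mazur's theorem, each $F\in\cX$ is within $1/3$, in the supremum norm, of a convex combination of finitely many functions $R(\cdot,y)$. Their values at $x$ then determine $F(x)$, which gives (b). This argument is from \cite{BY}.

For (c), we use the theorem that a stable relation admits binary trees of only bounded height \cite[Lemma 6.7.9]{Hodges}. A tree of height $n$ consists of elements $x_\sigma$, for binary strings $\sigma$ of length less than $n$, and elements $y_\tau$, for strings $\tau$ of length $n$. The requirement is that $R(x_\sigma,y_\tau)=i$ whenever $\tau$ begins with $\sigma i$.

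An open set that meets the $n$th derived set of $\cX$ contains two points of the $(n-1)$th derived set. Some coordinate $x$ separates them, and so splits the open set into two open sets that both meet the $(n-1)$th derived set. Repeat this $n$ times, and choose a function $R(\cdot,y_\tau)$ in each of the resulting non-empty open sets. This produces a tree of height $n$. Hence the $n$th derived set is empty for large $n$.
\end{proof}

\end{document}
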